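\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\R}{{\mathbf{R}}}
\newcommand{\PP}{{\mathbf{P}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\e}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Sharp equidistribution of Fekete points]{The sharp rate of equidistribution of Fekete points on complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

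\begin{abstract}
We determine how fast Fekete points converge to the equilibrium measure. For a big line bundle and a H\"older regular weighted set, the error against $C^\gamma$ test functions is $O((\log k/k)^{\gamma/2})$ for all $0<\gamma\le2$. This is optimal in every dimension, including the logarithm. For real sets the Wasserstein distance is $O(\log^2k/k)$. The proof shows that a local version of the dimension is almost additive on Koszul complexes.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{Fekete points} of a compact set $E\subset\C$ are the $k+1$ points of $E$ that maximize the product of their mutual distances. If $E$ has positive capacity, they equidistribute towards its equilibrium measure. If its Green function is H\"older continuous, logarithmic potential theory also bounds the discrepancy (see \cite{AB}). In $\C^n$ one maximizes instead the Vandermonde determinant of the polynomials of degree at most $k$. Equidistribution then remained a conjecture until Berman and Boucksom \cite{BB1} proved it, in the wider setting of big line bundles (see also \cite{BBW}). Their argument gives no rate. The purpose of this paper is to find the optimal one.

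We use the notation of \cite{BB1}. Let $L$ be a big line bundle over a compact connected complex manifold $X$ of dimension $n$. Let $E\subset X$ be compact and non-pluripolar, and let $\phi$ be a continuous weight on $L$, so that $|f|_{k\phi}=|f|e^{-k\phi}$ for $f\in H^0(kL)$. The \emph{equilibrium weight} $\phi_E$ is the supremum of the psh weights that are at most $\phi$ on $E$. The normalized \emph{equilibrium measure} is
$$\mu:=M^{-1}\MA(\phi_E^*),\qquad M:=\vol(L).$$
Set $N_k:=h^0(kL)\sim Mk^n/n!$. A \emph{Fekete configuration} for $(E,k\phi)$ is a point $P_k\in E^{N_k}$ maximizing $|\det(f_i(x_j))|_{k\phi}$, where $(f_i)$ is any basis of $H^0(kL)$. If $\delta_{P_k}$ denotes the uniform probability measure on $P_k$, the theorem of \cite{BB1} reads
\begin{equation}\label{eq:BB}
\delta_{P_k}\to\mu\quad\text{weakly.}
\end{equation}
Following \cite{DMN}, we measure the error by
$$\dist_\gamma(\nu,\nu'):=\sup\Big\{\int v\,d(\nu-\nu'):\ \|v\|_{C^\gamma(X)}\le1\Big\}.$$
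Thus $\dist_1$ is equivalent to the Wasserstein distance.

We call $(E,\phi)$ \emph{H\"older regular} if, for some $\alpha\in(0,1]$ and $C>0$, the weight $\phi$ is $\alpha$-H\"older on $X$ and
\begin{equation}\label{eq:H}
\phi_E\le\phi+C\dist(\cdot,E)^\alpha.
\end{equation}
Inequality \eqref{eq:H} is automatic if $E=X$. For ample $L$ it holds, with some exponent, whenever $\phi$ and $\phi_E$ are H\"older. This covers smoothly bounded domains \cite{DMN}, generic real submanifolds \cite{Vu} and uniformly polynomially cuspidal sets \cite{AN}.

\begin{thm}\label{thm:main}
Let $L$ be big and $(E,\phi)$ H\"older regular. For each $0<\gamma\le2$ there is $C>0$ such that, for all large $k$, every Fekete configuration $P_k$ for $(E,k\phi)$ satisfies
$$\dist_\gamma(\delta_{P_k},\mu)\le C\Big(\frac{\log k}{k}\Big)^{\gamma/2}.$$
\end{thm}

Neither the exponent nor the logarithm can be improved.

\begin{thm}\label{thm:sharp}
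Let $L$ be ample, $E=X$, and let $\e_k\to0$. There is a psh weight $\phi$, of class $C^{1,\alpha}$ for all $\alpha<1$, such that for infinitely many $k$ every Fekete configuration for $(X,k\phi)$ satisfies
$$\dist_\gamma(\delta_{P_k},\mu)\ge\e_k\Big(\frac{\log k}{k}\Big)^{\gamma/2}\qquad(0<\gamma\le2).$$
\end{thm}

Better rates hold for real sets and for $C^2$ weights.

\begin{thm}\label{thm:special}
\textup{(i)} In Theorem \ref{thm:main}, suppose that $X\subset\PP^d$ and that $E$ lies in $\R^d\subset\C^d\subset\PP^d$. Then $\dist_1(\delta_{P_k},\mu)\le C\log^2k/k$.

\textup{(ii)} If $L$ is ample, $E=X$ and $\phi$ is any $C^2$ weight, then $\dist_1(\delta_{P_k},\mu)\le Ck^{-1/2}$.
\end{thm}

When $E=X$ and $\phi$ is smooth and strictly psh, Lev and Ortega-Cerd\`a \cite{LO} proved that $\dist_1(\delta_{P_k},\mu)\asymp k^{-1/2}$. Part (ii) removes their curvature assumption. For more general pairs $(E,\phi)$ and ample $L$, Dinh, Ma and Nguy\^en \cite{DMN} obtained the bound $(\log^3k/k)^{\beta\gamma}$, where $\beta\le1/36$ depends on the H\"older exponent. This was extended to further classes of sets in \cite{Vu,AN}. On Riemann surfaces, Wu \cite{Wu} recently obtained $\dist_2\le C(\log k/k)^{1/2}$ for smoothly bounded domains. Theorem \ref{thm:main} gives the square of this bound in all dimensions. We know of no earlier rate for big line bundles.

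The earlier general estimates quantify the variational argument of \cite{BB1}, which costs a square root. We argue differently. Let $b(m)$ be the sum of a test function over $P_m$. We view $b(m)$ as a local dimension of $H^0(mL)$, in the spirit of Landau's method as used in \cite{LO}. We show that local dimension is additive, up to $O(k^{n-1}\log k)$, on polynomially well-conditioned complexes. The Koszul complex of $n+1$ sections of $kL$ then makes $j\mapsto b(jk)$ almost a polynomial, and residue duality removes its subleading term.

That a small jump in dimension localizes a reproducing kernel is an idea going back to the Christoffel--Darboux formula; see \cite{BO,Fi} for several variables. Our treatment of the Koszul complex follows H\"ormander \cite{Ho}, in the formalism of Andersson \cite{An}.

\begin{rem}
On the real sphere $S^n$, no measure with $O(k^n)$ atoms is closer than $c/k$ to the invariant measure in $\dist_1$. So (i) is optimal up to the factor $\log^2k$. We do not determine the correct power of the logarithm there, nor whether (ii) has an analogue for $\gamma>1$.
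\end{rem}

\section{Proof of Theorem \ref{thm:main}}

Throughout, $k$ is large. Constants, including those in exponents, may change from line to line. They never depend on $k$, on the test function, or on the choice of Fekete configurations.

\subsection{Norms}
Since $L$ is big, $X$ has a projective modification. Sections, psh weights, Fekete configurations, condition \eqref{eq:H} and test functions all lift to it. We may thus assume $X\subset\PP^d$.

Put $\psi:=\phi_E^*$ and $\|f\|_E:=\sup_E|f|_{m\phi}$ for $f\in H^0(mL)$. We write $|\cdot|_\psi$ for the pointwise norm induced by $\psi$ on any power of $L$. By the definition of $\psi$ and \eqref{eq:H},
\begin{equation}\label{eq:ext}
|f|_\psi\le\|f\|_E\quad\text{on }X,\qquad\psi\le\phi+C.
\end{equation}
Let $x\in E$ and $m=O(k)$, and let $B_x$ be the coordinate ball of centre $x$ and radius $k^{-1/\alpha}$. In a trivialization from a fixed finite atlas, \eqref{eq:H} gives
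\begin{equation}\label{eq:ball}
m\psi\le m\phi(x)+C\quad\text{on }B_x.
\end{equation}
Fix a Fekete configuration $P_m$ for each $m$. By maximality, its Lagrange sections have $\|\cdot\|_E=1$. Hence $\|f\|_E\le\sum_{x\in P_m}|f(x)|_{m\phi}$.

\begin{lem}\label{lem:norm}
\textup{(a)} Fix $p\ge0$ and a nonzero holomorphic section $\vartheta$ of a Hermitian line bundle. For $f\in H^0(mL)$ and $m=O(k)$,
$$\|f\|_E^2\le k^C\int_X|f|_\psi^2|\vartheta|^{2p}\,dV.$$
In particular $\|f\|_E\le k^C\|\vartheta f\|_E$ if $\vartheta$ is a section of a power of $L$.

\textup{(b)} For a fixed line bundle $B$, $h^0(mL+B)-h^0(mL)=O(m^{n-1})$.
\end{lem}
\begin{proof}
(a) Let $\operatorname{av}$ denote the mean over $B_x$. By subharmonicity and Jensen's inequality,
$$\log|f(x)|^2\le\log\operatorname{av}\big(|f|^2|\vartheta|^{2p}\big)-2p\operatorname{av}\log|\vartheta|.$$
Means of a psh function over balls are convex in the logarithm of the radius, so $\operatorname{av}\log|\vartheta|\ge-C\log k$. Now use \eqref{eq:ball}. The second assertion follows from the case $p=1$ and \eqref{eq:ext}.

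(b) Take a smooth very ample divisor $Y$ with $Y\pm B$ effective. Restriction to $Y$ shows that $h^0(mL+Y)-h^0(mL-Y)=O(m^{n-1})$.
\end{proof}

\subsection{Local dimension}
Let $S\subset E$ be finite, and let $H=\bigoplus_{x\in S}H_x$ be an orthogonal sum of finite dimensional Hermitian spaces. Functions on $S$ act on $H$ by multiplication. A linear map between two such sums is \emph{local} if it preserves the summands. Represent each $x\in S$ by a unit vector $a(x)=(a_0(x),\dots,a_d(x))\in\C^{d+1}$. For a subspace $V\subset H$ with orthogonal projection $\Pi=\Pi_V$, and a real continuous function $v$ on $E$, set
$$\tau(V):=\tr(\Pi v),\qquad\rho(V):=\dim\Big(\sum_ia_iV\Big)-\dim V.$$
Let $[v]$ be the least constant such that
\begin{equation}\label{eq:semi}
|\tr(g(1-\Pi)v\Pi)|\le[v]\,\rho(V)
\end{equation}
for all $S,H,V$ and all local self-adjoint $g$ of norm at most $1$. Put
$$\e(k):=k^{n-1}\Big([v]\log k+\sup_E|v|\Big).$$

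Consider, for each $k$, a complex of bounded length of subspaces $V_p\subset H_p$, with differentials $T_p:V_p\to V_{p-1}$. We call it \emph{almost exact} if:
\begin{itemize}
\item[(A1)] $\dim V_p=O(k^n)$ and $\|T_p\|\le k^C$;
\item[(A2)] each nonzero $T_p$ equals $(1-\Pi_U)\Theta|_{V_p}$, for a local map $\Theta$ and a subspace $U\subset H_{p-1}$ with $\rho(V_p)+\rho(U)=O(k^{n-1})$;
\item[(A3)] $\ker T_p$ has a subspace of codimension $O(k^{n-1})$ whose unit vectors have preimages under $T_{p+1}$ of norm at most $k^C$.
\end{itemize}
The next two lemmas are proved in \S\ref{sec:elem}.

\begin{lem}\label{lem:comm}
We have $[v]\le C\|v\|_{C^2(X)}$.
\end{lem}

\begin{lem}\label{lem:add}
An almost exact complex satisfies $\sum_p(-1)^p\tau(V_p)=O(\e(k))$.
\end{lem}

Given $k$, take $S:=\bigcup_{m\le2nk}P_m$ and choose a $\phi$-unit vector of $L$ at each point of $S$. For $m\le2nk$ this embeds $H^0(mL)$ in $\C^S$. The induced norm is equivalent to $\|\cdot\|_E$ up to a factor $k^C$, and $\rho(H^0(mL))=O(k^{n-1})$ by Lemma \ref{lem:norm}(b).

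\begin{prop}\label{prop:koszul}
There are $s_0,\dots,s_n\in H^0(kL)$ with the following properties. Let
$$V_p=\textstyle\bigwedge^p\C^{n+1}\otimes H^0((j-p)kL),\qquad0\le p\le\min(j,n+1),$$
be their Koszul complex. For $n<j\le2n$ it is almost exact. For $j=n$ it becomes almost exact after adding a term $V_{-1}=\overline W\subset\C^S$, where $W\subset H^0(kL)$ has codimension $O(k^{n-1})$.
\end{prop}

\subsection{Deduction of the theorem}
Set $b(m):=\sum_{x\in P_m}v(x)$. We write $\approx$ for equality up to $O(\e(k))$.

The restriction map $H^0(mL)\to\C^{P_m}$ is an almost exact two-term complex, so $\tau(H^0(mL))\approx b(m)$. Multiplication by a fixed nonzero section of $cL$ is also almost exact, by Lemma \ref{lem:norm}, so $b(k+c)\approx b(k)$. Using two consecutive large values of $c$ gives
\begin{equation}\label{eq:step}
b(k+1)\approx b(k).
\end{equation}

Put $\beta_j:=b(jk)$ for $j\ge0$ and $\beta_{-1}:=(-1)^nb(k)$. Since $\tau(\overline W)=\tau(W)\approx b(k)$, Proposition \ref{prop:koszul} and Lemma \ref{lem:add} give
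$$\sum_{p=0}^{n+1}(-1)^p\binom{n+1}p\beta_{j-p}\approx0\qquad(n\le j\le2n).$$
Let $Q_k(t)=\sum_{i=0}^nq_i(k)t^i$ interpolate $\beta_0,\dots,\beta_n$ at $0,\dots,n$. These relations say that $Q_k(j)\approx\beta_j$ for $-1\le j\le2n$.

For $k'\in\{2k,2k+1\}$, \eqref{eq:step} then gives $Q_{k'}(j)\approx Q_k(2j)$ for $0\le j\le n$. Hence
\begin{equation}\label{eq:rec}
q_i(k')\approx2^iq_i(k).
\end{equation}
Since $\e(k')\ge2^{n-1}\e(k)$, induction on $k$ yields $q_i(k)\approx0$ for $i\le n-2$. The relation $Q_k(-1)\approx(-1)^nQ_k(1)$ now gives $q_{n-1}(k)\approx0$ as well. Thus $b(k)=Q_k(1)\approx q_n(k)$, and \eqref{eq:rec} becomes
$$b(2k)\approx2^nb(k).$$
Divide by $(2k)^n$, sum over $k,2k,4k,\dots$, and identify the limit by \eqref{eq:BB}. We obtain
$$b(k)=\frac{Mk^n}{n!}\int v\,d\mu+O(\e(k)).$$
The choice $v=1$, for which $[v]=0$, shows that $N_k=Mk^n/n!+O(k^{n-1})$. Therefore
\begin{equation}\label{eq:key}
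\Big|\int v\,d(\delta_{P_k}-\mu)\Big|\le\frac Ck\Big([v]\log k+\sup_E|v|\Big).
\end{equation}
With Lemma \ref{lem:comm}, this proves the theorem for $\gamma=2$. If $\gamma<2$ and $\|v\|_{C^\gamma}\le1$, regularization at scale $r$ gives $v_r$ with $|v-v_r|\le Cr^\gamma$ and $\|v_r\|_{C^2}\le Cr^{\gamma-2}$. Taking $r^2=\log k/k$ finishes the proof.\qed

\subsection{Proof of Proposition \ref{prop:koszul}}
Fix a nonzero meromorphic $n$-form $\zeta$. By Kodaira's lemma we can choose a very ample $A$, an integer $c$, and nonzero sections $h\in H^0(A)$ and $h'\in H^0(cL-A)$ such that $h'$ and $\zeta$ have no zeros or poles on $X^\circ:=\{h\ne0\}$. Let $\phi_A$ be a smooth weight on $A$ with $\omega:=dd^c\phi_A>0$, normalized so that $y:=-\log|h|_{\phi_A}\ge2$. Set
$$\theta:=hh'\in H^0(cL),\qquad\Lambda:=ke^y,\qquad\varphi_+:=c^{-1}(\log|h'|+\phi_A).$$
Then $\varphi_+$ is a psh weight on $L$, and
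\begin{equation}\label{eq:plus}
-Cy\le\varphi_+-\psi\le C,\qquad|\theta|_\psi\le Ce^{-y}.
\end{equation}
In particular $\psi$ is locally bounded on $X^\circ$.

\begin{lem}\label{lem:sections}
There are $s_0,\dots,s_n\in H^0(kL)$ with $\|s_i\|_E\le k^C$ such that $\sigma:=\bar s/|s|^2$ satisfies $|\sigma|_\psi+|\dbar\sigma|_\psi\le\Lambda^C$ on $X^\circ$.
\end{lem}
\begin{proof}
We use the Ohsawa--Takegoshi theorem in the following form \cite{De2}. There are $a\in\mathbf N$ and $C$ such that, for every line bundle $F$ with a psh weight $\varphi$ and every $x$ with $\varphi(x)>-\infty$, some $f\in H^0(F+aA)$ has pointwise norm $1$ at $x$ and $L^2$ norm at most $C$, for the weight $\varphi+a\phi_A$.

Apply this to $\varphi=(k-ac)\psi$ and $x\in X^\circ$. By \eqref{eq:plus} and Lemma \ref{lem:norm}, the section $h'^af\in H^0(kL)$ has $\|h'^af\|_E\le k^C$ and $|h'^af|_\psi(x)\ge\Lambda(x)^{-C}$. Expanding it in the Lagrange basis $(f_1,\dots,f_N)$ of $P_k$ gives $\sum|f_i|^2_\psi\ge\Lambda^{-C}$ on $X^\circ$.

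The closure $Y\subset\PP^{N-1}$ of the image of $(f_i)$ has dimension $n$ and degree at most $Mk^n$. By Lelong's lower bound for the volume of $Y$ in small balls, $Y$ has an $r$-net with at most $Ck^nr^{-2n}$ points. Let $G$ be a standard complex Gaussian $(n+1)\times N$ matrix. With probability at least $1/2$ we have $\|G\|\le R:=\sqrt{2(n+1)N}$. For a unit vector $w$, the probability that $|Gw|\le2Rr$ is at most $(2Rr)^{2n+2}$. Take $r=k^{-C}$ with $C$ large. A union bound over the net provides $G$ with $\|G\|\le R$ and $|Gw|\ge Rr|w|$ on the cone over $Y$. Then $s:=G(f_1,\dots,f_N)$ satisfies $\|s_i\|_E\le k^C$ and $|s|_\psi\ge\Lambda^{-C}$.

Finally, $\dbar\sigma_i=|s|^{-4}\sum_js_j\overline{w_{ij}}$, where $w_{ij}=s_jds_i-s_ids_j$ is a holomorphic section of $T_X^*\otimes2kL$. Enlarge $a$ so that $T_X\otimes aA$ is generated by finitely many sections $\nu$. Cauchy's estimates on the balls $B_x$, with \eqref{eq:ext} and \eqref{eq:ball}, give $\|h'^aw_{ij}(\nu)\|_E\le k^C$. By \eqref{eq:ext} and \eqref{eq:plus}, $|w_{ij}|_\psi\le\Lambda^C$.
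\end{proof}

Call a form $\xi$ on $X^\circ$, with values in a power of $L$, \emph{moderate} if
$$\int|\xi|_\psi^2\,\Lambda^{-C}\omega^n\le1$$
for some $C$ independent of $k$. We refer to $C$ as its \emph{order}. For a fixed integer $l$, to be chosen below, set
$$W:=\theta^lH^0((k-lc)L)\subset H^0(kL).$$
This subspace has codimension $O(k^{n-1})$.

\begin{lem}\label{lem:dbar}
Let $\xi$ be a moderate $\dbar$-closed $(0,q)$-form with values in $ikL$, where $q\ge1$ and $-1\le i\le2n$. If $i=-1$ and $q=n$, assume that $\int f\xi\wedge\zeta=0$ for all $f\in W$. Then $\xi=\dbar\beta$ with $\beta$ moderate. The order of $\beta$ depends only on that of $\xi$, and also on $l$ in the case $i=-1$, $q=n$.
\end{lem}
\begin{proof}
The form $\Omega:=dd^c(y-\log y)$ is a complete K\"ahler metric on $X^\circ$, and $\omega/2\le\Omega\le Ce^{2y}\omega$. Let $F$ be a line bundle on $X^\circ$ with a smooth weight $\varphi$ such that $dd^c\varphi\ge\Omega$. The Bochner--Kodaira inequality gives
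$$\|\eta\|^2\le C\big(\|\dbar\eta\|^2+\|\dbar^*\eta\|^2\big)$$
for $F$-valued $(n,q)$-forms with $q\ge1$, and for $(-F)$-valued $(0,q)$-forms with $q<n$. Hence, in these bidegrees with $q\ge1$, closed $L^2$ forms are exact, with a uniform estimate \cite[Ch.~VIII]{De1}. The inequality in bidegree $(0,n-1)$ also shows that $\dbar$ has closed range in bidegree $(0,n)$, with the same estimate. That range is the annihilator of the $L^2$ holomorphic $F$-valued $n$-forms.

Let $\chi:=\log|s|$, so that $-C\log\Lambda\le\chi-k\psi\le C\log k$. Let $K$ be a large constant. If $i\ge0$, apply the above to $\xi\wedge\zeta$ with the weight $\varphi=i\chi+Ky-\log y$.

If $i=-1$, take $F=kL$, $a=c(K+1)$ and
$$\varphi=(1-a/k)\chi+a\varphi_+-Ky-\log y.$$
Then $dd^c\varphi\ge\Omega$, and by \eqref{eq:plus}
$$-C_K\log\Lambda\le\varphi-k\psi\le C_K\log k-Ky.$$
So for large $K$ the form $\xi$ has $L^2$ norm at most $k^C$, and the resulting solution is moderate. It remains to check solvability when $q=n$. If $K$ is large in terms of $l$ and $f\zeta$ is holomorphic and $L^2$ for $\varphi$, then $f/\theta^l$ is square integrable on $X$ for a smooth metric. Hence $f\in W$, and $\xi$ annihilates $f\zeta$.
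\end{proof}

Let $\cK^{p,q}$ be the space of $(0,q)$-forms on $X^\circ$ with values in $\bigwedge^p\C^{n+1}\otimes(j-p)kL$. With the usual sign rule, contraction $\iota$ with $s$ and $\dbar$ are anticommuting odd derivations, and $\iota\sigma=1$. Set
$$\nabla:=\iota-\dbar,\qquad u:=\sum_{q=0}^n\sigma(\dbar\sigma)^q.$$
Then $\nabla^2=0$ and $\nabla u=1$. By Lemma \ref{lem:sections}, $\iota$ and multiplication by $u$ preserve moderate forms. Unit vectors of $V_p$ are moderate by \eqref{eq:ext}. Conditions (A1) and (A2) are clear for the Koszul differentials, with $U=0$.

We shall use the following observation twice.
\begin{itemize}
\item[($*$)] Let $Z$ be a Hermitian space of dimension $O(k^n)$. Suppose that to each vector of an orthonormal basis we have assigned a moderate holomorphic section of $mL$ on $X^\circ$, where $0\le m\le2nk$, and extend linearly. Then, on a subspace of codimension $O(k^{n-1})$, the resulting map takes values in $H^0(mL)$ and has norm at most $k^C$.
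\end{itemize}
Indeed, after multiplication by a fixed power $\theta^a$ the sections are square integrable, so they lie in $\theta^{-a}H^0((m+ac)L)$. Both parts of Lemma \ref{lem:norm} then apply.

\smallskip\emph{The last map when $j=n$.} For $g\in\cK^{0,0}$, put $\Phi(g):=\sigma(\dbar\sigma)^ng\in\cK^{n+1,n}$. This is a $(0,n)$-form with values in $-kL$.

Suppose that $\eta=\sum_{q=0}^n\eta_q$, with $\eta_q\in\cK^{q+1,q}$, is moderate and that $\nabla\eta=g\in\cK^{0,0}$. Then $\nabla(u\eta)=\eta-ug$, so $\eta_n-\Phi(g)$ is $\dbar$ of a moderate form. Elements of $W$ satisfy $|f|_\psi=O(e^{-ly})$ by \eqref{eq:ext} and \eqref{eq:plus}. If $l$ is large compared with the order of $\eta$, Stokes' theorem for integrable forms on the complete manifold $(X^\circ,\Omega)$ gives
\begin{equation}\label{eq:stokes}
\int f\,\Phi(g)\wedge\zeta=\int f\,\eta_n\wedge\zeta\qquad(f\in W).
\end{equation}
We apply this twice below, to forms whose order does not depend on $l$. We fix $l$ large enough for both applications and for the next integral to converge.

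On $\theta^lH^0(((n+1)k-lc)L)$, consider the functional
$$\ell(F):=\int F\sigma(\dbar\sigma)^n\wedge\zeta.$$
By Lemmas \ref{lem:norm} and \ref{lem:sections}, $|\ell(F)|\le k^C\|F\|_E$. Hence $\ell(F)=\sum_{x\in S}\lambda(x)F(x)$ for some $\lambda\in\C^S$ with $|\lambda|\le k^C$. Define $T_0g:=\Pi_{\overline W}(\lambda g)$ for $g\in V_0$. Then
\begin{equation}\label{eq:T0}
\sum_{x\in S}(T_0g)(x)f(x)=\int f\,\Phi(g)\wedge\zeta\qquad(f\in W).
\end{equation}
Applying \eqref{eq:stokes} to $\eta=\eta_0\in V_1$ shows that $T_0T_1=0$.

Condition (A2) holds for $T_0$ with $U=\overline W^\perp$, the annihilator of $W$ for the bilinear pairing on $\C^S$. Indeed $\sum a_iU$ annihilates $W':=\theta^lH^0((k-lc)L-\cO(1))$, which embeds in $\C^S$. So $\rho(U)\le\dim W-\dim W'=O(k^{n-1})$.

\smallskip\emph{Condition \textup{(A3)} for $p\ge0$.} The case $p=j$ is trivial, since $V_j$ has bounded dimension. Otherwise let $\xi\in\ker T_p$ be a unit vector. Then $\eta:=u\xi$ is moderate, has components $\eta_q\in\cK^{p+1+q,q}$, and satisfies $\nabla\eta=\xi$.

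Its top component $\eta_q$ is $\dbar$-closed. If $q\ge1$, write $\eta_q=\dbar\beta$ by Lemma \ref{lem:dbar} and replace $\eta$ by $\eta+\nabla\beta$. This lowers $q$. The exceptional case of that lemma occurs only at the first step, when $j=n$ and $p=0$. There $\eta_n=\Phi(\xi)$, and the required orthogonality is $T_0\xi=0$, by \eqref{eq:T0}. After at most $n$ steps we reach a moderate holomorphic $\eta_0$ with $\iota\eta_0=\xi$. Now apply ($*$) to its components.

\smallskip\emph{Condition \textup{(A3)} for $p=-1$.} Let $w\in\overline W$ be a unit vector. By Lemma \ref{lem:norm}(a) and the Riesz representation theorem, there is a moderate $\eta_n\in\cK^{n+1,n}$ such that
$$\sum_{x\in S}w(x)f(x)=\int f\,\eta_n\wedge\zeta\qquad(f\in H^0(kL)).$$
Solve successively $\dbar\eta_{q-1}=\iota\eta_q$ for $q=n,\dots,1$. Each right-hand side is $\dbar$-closed and takes values in $(n-q)kL$, so Lemma \ref{lem:dbar} applies. All the orders are independent of $l$.

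The section $g:=\iota\eta_0=\nabla\sum_q\eta_q$ is holomorphic and moderate. By ($*$), we may arrange that $g\in V_0$ and $\|g\|\le k^C\|w\|$ for all $w$ in a subspace of codimension $O(k^{n-1})$. For such $w$, \eqref{eq:stokes} and \eqref{eq:T0} give $T_0g=w$.\qed

\subsection{Two elementary lemmas}\label{sec:elem}
We denote by $\Pi_{xy}:H_y\to H_x$ the blocks of $\Pi$, and by $\|\cdot\|_2$ the Hilbert--Schmidt norm. Since $\Pi^2=\Pi$,
\begin{equation}\label{eq:cov}
\tr(g(1-\Pi)v\Pi)=\sum_{x,y}(v(x)-v(y))\tr(g_x\Pi_{xy}\Pi_{yx}).
\end{equation}
The traces on the right are real and bounded by $\|\Pi_{xy}\|_2^2$ when $g$ is as in \eqref{eq:semi}.

\begin{proof}[Proof of Lemma \ref{lem:comm}]
Write $\rho=\rho(V)$. Let $\Pi'$ be the projection onto $\sum a_iV$, and let $Q:=\sum a_i\Pi\bar a_i$. Then $0\le Q\le\Pi'$ and $\tr Q=\dim V$. So $R:=\Pi'-Q$ satisfies $0\le R\le1$, $\tr R=\rho$ and $\|R\|_2^2\le\rho$. Moreover
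$$\|Q\|_2^2=\tr(\Pi'-R)^2\ge\dim V-\rho.$$
Now $Q_{xy}=\langle a(x),a(y)\rangle\Pi_{xy}$, and $d(x,y)^2:=1-|\langle a(x),a(y)\rangle|^2$ is comparable to the squared distance. We get
\begin{equation}\label{eq:HS}
\sum_{x,y}d(x,y)^2\|\Pi_{xy}\|_2^2\le\rho.
\end{equation}

Let $\|v\|_{C^2}\le1$, and extend $v$ to $\PP^d$ with bounded $C^2$ norm. Taylor's formula, in unitary coordinates with $a(x)=(1,0,\dots,0)$, gives
$$v(y)-v(x)=\operatorname{Re}\big(\lambda_x(a(y))\langle a(x),a(y)\rangle\big)+O(d(x,y)^2).$$
Here $\lambda_x$ is a bounded linear form vanishing at $a(x)$, so $|\lambda_x(a(y))|\le Cd(x,y)$. By \eqref{eq:HS}, the remainder contributes $O(\rho)$ to \eqref{eq:cov}. Up to sign, the main term is the real part of
$$\sum_{x,y}\lambda_x(a(y))\tr\big(g_x(\Pi'_{xy}-R_{xy})\Pi_{yx}\big).$$
The part involving $\Pi'$ vanishes, because
$$\sum_y\Pi'_{xy}\lambda_x(a(y))\Pi_{yx}=(\Pi'\lambda_x(a)\Pi)_{xx}=(\lambda_x(a)\Pi)_{xx}=0.$$
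The part involving $R$ is $O(\rho)$, by the Cauchy--Schwarz inequality and \eqref{eq:HS}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:add}]
If $g$ is local and self-adjoint, the projection onto $e^{tg}V$ has derivative $(1-\Pi)g\Pi+\Pi g(1-\Pi)$. Hence
\begin{equation}\label{eq:var}
\frac d{dt}\tau(e^{tg}V)=2\operatorname{Re}\tr(g(1-\Pi)v\Pi).
\end{equation}
Let $T=T_p\ne0$ be as in (A2). For $t>0$, consider
$$G_t:=\{(\xi,t\Theta\xi+\eta):\xi\in V_p,\ \eta\in U\}\subset H_p\oplus H_{p-1}.$$
It is the image of $G_1$ under $\operatorname{diag}(1,t)$, and $\rho(G_t)=\rho(V_p)+\rho(U)$. By \eqref{eq:var} and \eqref{eq:semi}, $|t\frac d{dt}\tau(G_t)|\le C[v]k^{n-1}$.

On the other hand, $G_t$ is the orthogonal sum of $0\oplus U$ and the graph of $tT$. Put $w_t(\lambda):=t^2\lambda/(1+t^2\lambda)$. The singular value decomposition of $T$ gives
$$\tau(G_t)=\tau(U)+\tau(V_p)-\tr(w_t(T^*T)v)+\tr(w_t(TT^*)v),$$
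where operators on subspaces are extended by zero. Compare $t=k^{K}$ and $t=k^{-K}$ for a large constant $K$. With $w:=w_{k^K}-w_{k^{-K}}$, we find
$$\tr(w(T^*T)v)-\tr(w(TT^*)v)=O(\e(k)).$$
Let $\Delta_p:=T_p^*T_p+T_{p+1}T_{p+1}^*$. Its two summands have orthogonal ranges and $w(0)=0$. Therefore
$$\sum_p(-1)^p\tr(w(\Delta_p)v)=O(\e(k)).$$

Let $r_p$ be the number of singular values of $T_p$ that are at least $k^{-C}$. By (A3),
$$r_{p+1}\ge\dim\ker T_p-O(k^{n-1}),\qquad r_p\ge\operatorname{rank}T_p-O(k^{n-1}).$$
So all but $O(k^{n-1})$ eigenvalues of $\Delta_p$ on $V_p$ lie in $[k^{-2C},k^{2C}]$. On this interval $w\ge1-1/k$ if $K$ is large, and $0\le w\le1$ everywhere. Hence $\tr(w(\Delta_p)v)=\tau(V_p)+O(k^{n-1}\sup_E|v|)$, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}

We force the Fekete points out of many balls of radius about $\sqrt{\log k/k}$, without changing the curvature there. Write $\mu_\phi$ for the normalized equilibrium measure of $(X,\phi)$.

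\begin{lem}\label{lem:holes}
Let $\phi_0$ be smooth and strictly psh, and let $0<\eta<1$. There is $c>0$ such that for all large $k$ one can find a smooth strictly psh weight $\phi$ and a smooth function $v$ with
$$\|\phi-\phi_0\|_{C^{2-\eta}}\le\eta,\qquad\|v\|_{C^\gamma}\le c^{-1}(k/\log k)^{\gamma/2}\quad(0<\gamma\le2),$$
such that $\int v\,d(\mu_\phi-\delta_Q)>c$ for every Fekete configuration $Q$ for $(X,k\phi)$.
\end{lem}
\begin{proof}
Let $r^2=\kappa\log k/k$, with $\kappa>0$ to be chosen. In a fixed chart, take $\asymp r^{-2n}$ disjoint balls $B(z_i,2r)$. Fix a smooth function $0\le\beta\le1$, supported in $B(0,2)$ and equal to $1-|z|^2/2$ on $B(0,1)$. Set
$$w:=Kr^2\sum_i\beta\Big(\frac{z-z_i}r\Big),\qquad\phi':=\phi_0+w,$$
where $K$ is so large that $dd^c\phi'<0$ on each $B(z_i,r)$. Then $\|w\|_{C^2}\le C$ and $|dw|\le Cr$.

Let $P=(x_j)$ be a Fekete configuration for $(X,k\phi')$. The norm of its $j$-th Lagrange section attains its maximum $1$ at $x_j$, so $dd^c\phi'(x_j)\ge0$. Thus $P$ avoids the balls $B(z_i,r)$. That section vanishes at the other points of $P$. Cauchy's estimates at scale $k^{-1/2}$ therefore give $c_0>0$, independent of $\kappa$, such that the coordinate balls $B(x_j,\varrho)$ of radius $\varrho:=c_0k^{-1/2}$ are disjoint.

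Let $0\le\xi\le1$ be smooth, supported in $B(0,1/2)$ and equal to $1$ near $0$. For a small constant $a>0$, define
$$u_j:=a\varrho^2\,\xi\Big(\frac{z-x_j}\varrho\Big)\log\Big(\frac{|z-x_j|^2}{\varrho^2}+t_j^2\Big),\qquad\phi:=\phi_0+2Kr^2+\sum_ju_j.$$
Here $t_j>0$ is determined by $u_j(x_j)=w(x_j)-2Kr^2$. Thus $t_j\to0$ uniformly, $t_j\ge k^{-K\kappa/(ac_0^2)}$, and $u_j(x_j)\le u_j\le0$.

We have $dd^cu_j\ge-Ca\,dd^c\phi_0$. Fix $a$ so small that $\phi$ is strictly psh. Then fix $\kappa$ so small that $t_j\ge k^{-\eta/8}$. Since $|du_j|\le C\varrho/t_j$ and $|D^2u_j|\le C/t_j^2$, interpolation gives $\|\phi-\phi_0\|_{C^{2-\eta}}\to0$.

The function $\phi-\phi'$ vanishes on $P$. It is at least $Kr^2$ outside the balls $B(x_j,\varrho)$, and at least $w(x_j)-w\ge-Cr\varrho$ inside them. Let $Q$ be a Fekete configuration for $(X,k\phi)$. The maximality of $P$ for $\phi'$ and of $Q$ for $\phi$ gives
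$$\sum_{x\in Q}(\phi-\phi')(x)\le\sum_{x\in P}(\phi-\phi')(x)=0.$$
So the proportion of points of $Q$ outside the balls $B(x_j,\varrho)$ is $O(\varrho/r)$, which tends to $0$.

Take $v:=\sum_i\xi((z-z_i)/r)$, so that $\|v\|_{C^\gamma}\le Cr^{-\gamma}$. Its support misses all the balls $B(x_j,\varrho)$. Hence $\int v\,d\delta_Q\to0$, while $\int v\,d\mu_\phi=\int v\,d\mu_{\phi_0}$ is bounded below.
\end{proof}

For fixed $k$, $v$ and $c$, the last inequality of the lemma is an open condition on $\phi$ among continuous psh weights, in the uniform topology. Indeed $\mu_\phi$ depends continuously on $\phi$, and limits of Fekete configurations are Fekete configurations.

Apply the lemma repeatedly, obtaining weights $\phi_i$, constants $c_i$ and degrees $k_i\to\infty$ with $\e_{k_i}\le c_i^2$. Choose $\eta_i\le2^{-i}$ so small that all these inequalities hold for $\phi:=\lim\phi_i$. This weight is psh and of class $C^{1,\alpha}$ for all $\alpha<1$. In degree $k_i$ it satisfies $\dist_\gamma\ge c_i^2(\log k_i/k_i)^{\gamma/2}$.\qed

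\section{Proof of Theorem \ref{thm:special}}

\subsection{Real sets}
The coordinates $t_i=a_i/a_0$ are real on $S$, and $V+t_iV\subset a_0^{-1}\sum_ja_jV$. So $(1-\Pi)t_i\Pi$ has rank at most $\rho=\rho(V)$. Both it and the commutator $[t_i,\Pi]$ therefore have trace norm $O(\rho)$.

By Duhamel's formula, $[\exp(\sqrt{-1}\lambda t_i),\Pi]$ has trace norm $O(|\lambda|\rho)$ for real $\lambda$. Its operator norm is at most $2$, so its squared Hilbert--Schmidt norm is also $O(|\lambda|\rho)$. Averaging over $|\lambda|\le1/r$ and summing over $i$ gives
\begin{equation}\label{eq:real}
\sum_{x,y}\min\big(1,|x-y|^2/r^2\big)\|\Pi_{xy}\|_2^2\le C\rho/r.
\end{equation}

Let $\|v\|_{C^1}\le1$. Extend $v|_E$ to a Lipschitz function on $\R^d$, and let $v_k$ be its regularization at scale $1/k$. Then $|v-v_k|\le C/k$ on $E$. In \eqref{eq:cov}, expand $v_k(y)$ to first order at $x$. The linear terms contribute $\sum_i\tr(g\,\partial_iv_k\,(1-\Pi)t_i\Pi)=O(\rho)$. The remainder is at most
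$$C\min(|x-y|,k|x-y|^2)\le C\sum_rr\min(1,|x-y|^2/r^2),$$
where $r$ runs over the powers of $2$ in $[1/k,1]$. By \eqref{eq:real}, $[v_k]\le C\log k$. Now (i) follows from \eqref{eq:key}.\qed

\subsection{Weights of class $C^2$}
Here we return to the variational method of \cite{BB1}. Fix a smooth strictly psh $\phi_0$, and put $dV:=\mu_{\phi_0}$ and $N:=N_k$. Let $\cE$ be the Monge--Amp\`ere energy, normalized by $\cE(\phi_0)=0$ and $d\cE=M^{-1}\MA$. The functional $\cF(\phi):=\cE(\phi_X)$ is concave and differentiable, with derivative $\mu_\phi$ \cite{BB2}.

Let $(e_i)$ be an orthonormal basis of $H^0(kL)$ for $L^2(dV,k\phi_0)$. By \cite{Ze}, $\sum|e_i|^2_{k\phi_0}=N(1+O(1/k))$ in $C^2$. Let $G(\phi)$ be the Gram determinant of $(e_i)$ for $L^2(dV,k\phi)$, and set
$$\cL_k(\phi):=-\frac{\log G(\phi)}{2kN},\qquad F_k(\phi):=-\frac1{2kN}\log\frac{\sup|\det(e_i(x_j))|_{k\phi}^2}{N!}.$$
We claim that, uniformly on $C^2$-bounded sets of weights,
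\begin{equation}\label{eq:energy}
F_k=\cF+O(1/k).
\end{equation}
The proof combines convexity arguments of Berndtsson \cite{Bn} and Donaldson \cite{Do}.

The submean inequality at scale $k^{-1/2}$ bounds the Bergman function of $k\phi$ by $CN$. Integration and Hadamard's inequality then give
$$N!\,G(\phi)\le\sup|\det|_{k\phi}^2\le(CN)^NG(\phi).$$
Thus $F_k=\cL_k+O(1/k)$, and it suffices to compare $\cL_k$ with $\cF$.

For the lower bound, let $\varphi_t$ be the bounded psh geodesic from $\phi_0$ to $\phi_X$. Then $|\dot\varphi_0|\le C$. As $\cE$ is concave, and affine along $\varphi_t$, we have $\cF(\phi)\le\int\dot\varphi_0\,dV$. Fix $c$ with $c\,dd^c\phi_0+\operatorname{Ric}(dV)>0$. By \cite{Bn}, minus the logarithm of the Gram determinant on $H^0(K_X+F)$ is convex along psh paths of weights on $F$. With $F=kL-K_X$, this shows that
$$t\mapsto\cL_k\big((1-c/k)\varphi_t+(c/k)\phi_0\big)$$
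is convex. Its derivative at $0$ is $\int\dot\varphi_0\,dV+O(1/k)$. Hence $\cL_k(\phi)\ge\cL_k(\phi_X)\ge\cF(\phi)-C/k$.

For the upper bound, choose $(e_i)$ so that $(e^{k\lambda_i}e_i)$ is orthonormal for $k\phi$. Then $|\lambda_i|\le C$ and $\cL_k(\phi)=N^{-1}\sum\lambda_i$. The path
$$\chi_t:=\frac1{2k}\log\Big(\frac1N\sum_ie^{2kt\lambda_i}|e_i|^2\Big)$$
is psh in $(t,x)$, so $\cE(\chi_t)$ is convex. At $t=0$ its value is $O(k^{-2})$ and its derivative is $\cL_k(\phi)+O(1/k)$. The bound on the Bergman function gives $\chi_1\le\phi_X+C/k$. Hence $\cL_k(\phi)\le\cF(\phi)+C/k$, which proves \eqref{eq:energy}.

Next let $v$ be smooth with $\|v\|_{C^1}\le1$. Let $S$ be the union of two Fekete configurations of degree $m$, for $\phi+tv$ and for $\phi-tv$. Let $g(s)$ be the logarithm of the Gram determinant on $S$ for the weight $m(\phi+sv)$. By \eqref{eq:var}, \eqref{eq:cov} and \eqref{eq:HS},
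$$g''=2m^2\sum_{x,y}(v(x)-v(y))^2|\Pi_{xy}|^2\le Cm^{n+1}.$$
By the Cauchy--Binet formula, $e^{g(s)}$ is a sum of at most $4^{N_m}$ squared Vandermonde determinants. Therefore
$$F_m(\phi+tv)+F_m(\phi-tv)-2F_m(\phi)\ge-Ct^2-C/m.$$
Let $m\to\infty$ and use the concavity of $\cF$. This gives
\begin{equation}\label{eq:quad}
\cF(\phi+tv)\ge\cF(\phi)+t\int v\,d\mu-Ct^2.
\end{equation}

Finally, regularizing a $C^1$ test function at scale $k^{-1/2}$ costs $O(k^{-1/2})$ and ensures $\|v\|_{C^2}\le Ck^{1/2}$. So \eqref{eq:energy} applies uniformly to $\phi+tv$ for $t=\pm k^{-1/2}$. By the definition of $F_k$,
$$F_k(\phi+tv)\le F_k(\phi)+t\int v\,d\delta_{P_k}.$$
Together with \eqref{eq:energy} and \eqref{eq:quad}, this gives $t\int v\,d(\delta_{P_k}-\mu)\ge-C/k$ for both signs of $t$. This proves (ii).\qed

\begin{thebibliography}{DMN}
\bibitem[AN]{AN} H. Ahn, N. C. Nguyen, Convergence speed for Fekete points on uniformly polynomially cuspidal sets, arXiv:2408.03053.
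\bibitem[An]{An} M. Andersson, Residue currents and ideals of holomorphic functions, Bull. Sci. Math. 128 (2004).
\bibitem[AB]{AB} V. Andrievskii, H.-P. Blatt, \emph{Discrepancy of signed measures and polynomial approximation}, Springer, 2002.
\bibitem[BB1]{BB1} R. Berman, S. Boucksom, Equidistribution of Fekete points on complex manifolds, arXiv:0807.0035.
\bibitem[BB2]{BB2} R. Berman, S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, Invent. Math. 181 (2010).
\bibitem[BBW]{BBW} R. Berman, S. Boucksom, D. Witt Nystr\"om, Fekete points and convergence towards equilibrium measures on complex manifolds, Acta Math. 207 (2011).
\bibitem[BO]{BO} R. Berman, J. Ortega-Cerd\`a, Sampling of real multivariate polynomials and pluripotential theory, Amer. J. Math. 140 (2018).
\bibitem[Bn]{Bn} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations, Ann. of Math. 169 (2009).
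\bibitem[De1]{De1} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book.
\bibitem[De2]{De2} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.
\bibitem[DMN]{DMN} T.-C. Dinh, X. Ma, V.-A. Nguy\^en, Equidistribution speed for Fekete points associated with an ample line bundle, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).
\bibitem[Do]{Do} S. K. Donaldson, Scalar curvature and projective embeddings, II, Q. J. Math. 56 (2005).
\bibitem[Fi]{Fi} S. Finski, On the localization of the Bergman kernel and applications to Toeplitz theory, arXiv:2508.03416.
\bibitem[Ho]{Ho} L. H\"ormander, Generators for some rings of analytic functions, Bull. Amer. Math. Soc. 73 (1967).
\bibitem[LO]{LO} N. Lev, J. Ortega-Cerd\`a, Equidistribution estimates for Fekete points on complex manifolds, J. Eur. Math. Soc. 18 (2016).
\bibitem[Vu]{Vu} D.-V. Vu, Equidistribution rate for Fekete points on some real manifolds, Amer. J. Math. 140 (2018).
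\bibitem[Wu]{Wu} H. Wu, Growth rate of balls of holomorphic sections on compact Riemann surfaces, arXiv:2604.12333.
\bibitem[Ze]{Ze} S. Zelditch, Szeg\H o kernels and a theorem of Tian, Int. Math. Res. Not. (1998).
\end{thebibliography}

\end{document}
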